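\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,esint}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{remark}[equation]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\G}{\mathbb G}
\newcommand{\Hh}{\mathbb H}
\newcommand{\T}{\mathcal T}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Lip}{Lip}

\begin{document}

\title[Dahlberg's theorem in Carnot groups]{Dahlberg's theorem holds in a Carnot group exactly when the first Heisenberg group is not a quotient}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the Carnot groups in which Dahlberg's theorem is true. If the first Heisenberg group $\Hh^1$ is not a quotient of $\G$, for instance if $\G=\Hh^n$ with $n\ge2$, then harmonic measure for the sub-Laplacian is an $A_\infty$ weight in every chord-arc domain, and in particular above every intrinsic Lipschitz graph. Every other Carnot group contains an intrinsic Lipschitz domain whose harmonic measure is singular. Behind this dichotomy is a characterization valid in all Carnot groups. For a chord-arc domain $\Omega$, the following are equivalent:
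\begin{itemize}
\item[(i)] Bounded harmonic functions in $\Omega$ satisfy Carleson measure estimates.
\item[(ii)] Harmonic measure is $A_\infty$ with respect to surface measure.
\item[(iii)] $\partial\Omega$ is uniformly rectifiable, with respect to vertical hyperplanes.
\end{itemize}
We also show that, up to a null set, the Poisson kernel is positive exactly where the Jones square function is finite.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Dahlberg's theorem \cite{Da77} states that harmonic measure in a Lipschitz domain of $\R^n$ is an $A_\infty$ weight with respect to surface measure. It is the foundation of the $L^p$ theory of the Dirichlet problem, and it extends to chord-arc domains \cite{DJ90,Se90}. For operators with anisotropic scaling it can break down: Kaufman and Wu \cite{KW80} showed that it is false for the heat equation. The missing ingredient there is parabolic uniform rectifiability, a square function bound for the distance from the boundary to vertical hyperplanes \cite{LM95,BHMN25}. Bortz, Hidalgo-Palencia, Hofmann and Warta \cite{BHHW26}, building on \cite{BHHLN23}, have now shown that this bound is equivalent to Carleson measure estimates for bounded caloric functions.

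Sub-Laplacians on Carnot groups are the other basic family of anisotropic operators. The Heisenberg groups have the same dilations as parabolic space, but their vertical direction is a commutator of horizontal ones. It is therefore unclear whether to expect the theorem of Dahlberg or the example of Kaufman and Wu. We show that both occur, and that a single algebraic condition decides between them.

\subsection{Main results}

Let $\G$ be a Carnot group of homogeneous dimension $N\ge3$, with horizontal gradient $\nabla$. Harmonic functions are the solutions of its sub-Laplacian. For a domain $\Omega$ we write $\Sigma=\partial\Omega$, $\delta=\dist(\cdot,\Sigma)$, $\sigma$ for surface measure and $\omega^p$ for harmonic measure. The remaining terms are defined in Section~\ref{sec:prelim}.

\begin{definition}[Carleson measure estimates, CME]
CME holds in $\Omega$ if there is $C$ such that every bounded harmonic function $v$ in $\Omega$ satisfies
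\[
\int_{\Omega\cap B(x,r)}|\nabla v|^2\delta\le C\|v\|_\infty^2\,r^{N-1},\qquad x\in\Sigma,\ 0<r<\diam\Sigma .
\]
\end{definition}

\begin{theorem}[Dahlberg's theorem in Carnot groups]\label{th:main}
Let $\G$ be a Carnot group.
\begin{enumerate}
\item If $\Hh^1$ is not a quotient of $\G$, then in every chord-arc domain of $\G$ we have $\omega\in A_\infty(\sigma)$, CME holds, and the boundary is uniformly rectifiable. The bounds depend only on $\G$ and the chord-arc constant.
\item If $\Hh^1$ is a quotient of $\G$, then $\G$ contains an intrinsic Lipschitz domain in which $\omega$ and $\sigma$ are mutually singular.
\end{enumerate}
\end{theorem}

Case (1) includes $\Hh^n$ for $n\ge2$, and all groups of Heisenberg type other than $\Hh^1$. By the usual maximal function argument, it makes the Dirichlet problem solvable with data in $L^p(\sigma)$ for some $p<\infty$. Case (2) includes $\Hh^1$, the Engel group and all free groups of step at least two. In these groups the next two theorems identify the good domains.

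\begin{theorem}[CME $\iff A_\infty\iff$ uniform rectifiability]\label{th:all}
Let $\Omega$ be a chord-arc domain in any Carnot group. The following are equivalent, with quantitative bounds:
\begin{enumerate}
\item CME holds in $\Omega$.
\item $\omega\in A_\infty(\sigma)$.
\item $\Sigma$ is uniformly rectifiable.
\end{enumerate}
\end{theorem}

\begin{theorem}[Pointwise version]\label{th:point}
Let $\Omega$ be a chord-arc domain in any Carnot group, and let $f$ be the density of the absolutely continuous part of $\omega^p$ with respect to $\sigma$. For $\sigma$-a.e.\ $x\in\Sigma$,
\[
f(x)>0\iff J(x):=\int_0^{\min\{1,\diam\Sigma\}}\beta(x,r)^2\,\frac{dr}r<\infty .
\]
\end{theorem}

The Euclidean and parabolic proofs rely on the fact that first derivatives of solutions are again solutions. Horizontal derivatives of harmonic functions are not harmonic, so we argue differently, without singular integrals or approximating graphs.
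\begin{itemize}
\item First, we view the difference between the Green function and an affine function in two ways. It solves a Dirichlet problem whose data measure the flatness of $\Sigma$. It also solves a Neumann problem whose data measure the oscillation of $\omega$ and of the normal. Smallness of either datum improves the affine approximation, so one decay estimate gives both directions of (2)$\iff$(3).
\item Second, we do not assume that $\Sigma$ is flat at most scales. A single flat tangent, which exists in every step by \cite{AKL09}, is enough to start the iteration.
\item Third, the oscillation of the normal is always square summable. It controls flatness as soon as each vertical hyperplane is generated by its own horizontal directions, and this is what excluding $\Hh^1$ quotients guarantees.
\end{itemize}
Unlike \cite{BHHW26}, we assume a Harnack chain condition, and we do not address domains without it.

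\subsection{Historical context}

Capogna and Garofalo \cite{CG98} developed the boundary theory of sub-Laplacians in nontangentially accessible domains. Quantitative absolute continuity was obtained by Capogna, Garofalo and Nhieu \cite{CGN02} for smooth domains with a uniform outer ball condition in groups of Heisenberg type. Orponen and Villa \cite{OV23} solved the $L^2$ Dirichlet problem in flag domains of $\Hh^1$, which are invariant under vertical translations. To our knowledge, general intrinsic Lipschitz domains had remained open in every nonabelian group.

The geometric side is better understood. Chousionis, Li and Young \cite{CLY22a} proved that intrinsic Lipschitz graphs in $\Hh^n$, $n\ge2$, are uniformly rectifiable in the sense used here. Chord-arc boundaries in $\Hh^n$ have big pieces of such graphs by F\"assler, Orponen and Rigot \cite{FOR20}. Thus the geometric assertion of Theorem~\ref{th:main}(1) is essentially known for $\Hh^n$, and we give an independent proof that covers all the groups in question. These groups are called hypergenerated in \cite{LNPV25}. In $\Hh^1$, Chousionis, Li and Young \cite{CLY22b} used the bumpy surfaces of Naor and Young \cite{NY22} to construct intrinsic Lipschitz graphs that are not uniformly rectifiable and have unbounded Riesz transform. Our example is a variant of theirs. Hoffman and Jaye \cite{HJ25} study singular integrals in parabolic space and in $\Hh^n$ side by side, with the same notion of uniform rectifiability.

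Several of our tools have Euclidean ancestors. Improvement of flatness for one-phase problems goes back to Alt and Caffarelli \cite{AC81}, and the Neumann linearization is central in De Silva \cite{DeS11}. Carleson estimates for the affine approximation of Green functions are due to David, Li and Mayboroda \cite{DLM22}, and were used by Bortz, Toro and Zhao \cite{BTZ23} to study $A_\infty$. Our coefficients $\alpha$ are modelled on Tolsa's \cite{To09}, and Lemma~\ref{lem:entropy} on a criterion of Fefferman, Kenig and Pipher \cite{FKP91}. The normalized blow-up in Section~\ref{sec:UR} is close in spirit to \cite{JNT18}. Section~\ref{sec:CME} adapts the good covers of \cite{KKPT16} and the random signs of \cite{GMT18,BHHW26}.

\subsection{Outline of the proof and the paper}

Section~\ref{sec:prelim} introduces the excess $E$ of the Green function, the size $\tau$ of the Dirichlet datum and the size $\alpha$ of the Neumann datum. Section~\ref{sec:data} bounds $\tau$ and $\alpha$. Section~\ref{sec:decay} shows that the smaller of the two controls $E$. In Section~\ref{sec:compare} we deduce a two-way comparison between $\omega$ and the $\beta$-numbers, and in Section~\ref{sec:CME} we relate $A_\infty$ to CME. Sections~\ref{sec:UR} and~\ref{sec:example} contain the two halves of the dichotomy. The main theorems are proved in Section~\ref{sec:proofs}.

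\section{Notation and preliminaries}\label{sec:prelim}

\subsection{Notation}

\begin{itemize}
\item The Lie algebra of $\G$ is $V_1\oplus\dots\oplus V_s$, with $[V_1,V_i]=V_{i+1}$, and $N=\sum i\dim V_i$. We fix any inner product on $V_1$ and identify $V_1$ with $\R^m$. For $a\in\R^m$, $X_a$ is the associated left-invariant field. We set $\nabla=(X_{e_1},\dots,X_{e_m})$, and the sub-Laplacian is $\sum X_{e_i}^2$.
\item Balls, Lipschitz functions and $W^{1,2}$ refer to the Carnot--Carath\'eodory distance $d$ and to $\nabla$. Haar measure satisfies $|B(p,r)|\approx r^N$. We write $B_\rho=B(0,\rho)$ for numerical $\rho>0$.
\item Convexity refers to exponential coordinates. By homogeneity, the convex hull of $B_\rho$ lies in $B_{C\rho}$.
\item $\pi:\G\to\R^m$ is the projection onto $V_1$. It is $1$-Lipschitz. The \emph{affine functions} $a\cdot\pi+c$ are harmonic, with gradient $a$.
\item For $|a|=1$, let $H_a=\{a\cdot\pi>0\}$ and $W_a=\partial H_a$. The set $W_a$ is a subgroup, with Lie algebra $a^\perp\oplus V_2\oplus\dots\oplus V_s$. The \emph{vertical hyperplanes} are the sets $\{a\cdot\pi=c\}$, and the distance to such a set is $|a\cdot\pi-c|$.
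\item $\Hh^1$ is a \emph{quotient} of $\G$ if there is a surjective homomorphism $\G\to\Hh^1$ that commutes with dilations.
\end{itemize}

\subsection{Geometric framework}

Let $\Omega$ be a connected open set which is bounded or has unbounded boundary. A \emph{boundary ball} is a ball $B=B(x,r)$ with $x\in\Sigma$ and $r<\diam\Sigma$. We write $\Delta=\Delta(x,r)=B\cap\Sigma$.

\begin{definition}[Chord-arc domains]
$\Omega$ is \emph{chord-arc} with constant $M$ if:
\begin{enumerate}
\item Every boundary ball $B$ contains a ball of radius $r/M$ in $\Omega$, whose center we call $A_B$, and a ball of radius $r/M$ in $\G\setminus\overline\Omega$ (corkscrews).
\item Any $p,q\in\Omega$ are joined by a chain of at most $M\big(1+\log^+\frac{d(p,q)}{\min\{\delta(p),\delta(q)\}}\big)$ consecutively intersecting balls $B(p_i,r_i)$, with $p_i\in\Omega$ and $2r_i\le\delta(p_i)\le Mr_i$ (Harnack chains).
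\item $\nabla 1_\Omega=\nu\sigma$, where $|\nu|=1$ and $\sigma$ is a measure with $\sigma(B)\le Mr^{N-1}$ for all boundary balls.
\end{enumerate}
\end{definition}

By (1) and the relative isoperimetric inequality \cite{GN96}, also $\sigma(B)\gtrsim r^{N-1}$. Thus $\sigma$ is Ahlfors regular and comparable to $\mathcal H^{N-1}|_\Sigma$. Mollification gives the Gauss--Green formula
\begin{equation}\label{eq:GG}
\int_\Omega\nabla\zeta=-\int\zeta\,\nu\,d\sigma,\qquad\zeta\in\Lip_c(\G).
\end{equation}
Constants depending only on $\G$ and $M$ are called \emph{structural}. The letter $K$ denotes a large structural constant, which may be increased finitely many times.

\begin{definition}[Intrinsic Lipschitz domains]
An open set $\emptyset\ne\Omega\ne\G$ is an \emph{intrinsic Lipschitz domain} if $\overline\Omega\cdot\mathcal C\subset\Omega$, where $\mathcal C=\bigcup_{t>0}B(\exp(ta),\lambda t)$ for some unit vector $a$ and some $\lambda>0$.
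\end{definition}

This class contains the half-spaces $H_a$ and the epigraphs of entire intrinsic Lipschitz functions \cite{FS16}. Its members are chord-arc, by Lemma~\ref{lem:lipCAD}.

We use the dyadic systems of \cite{HK12} on $\Sigma$. Each generation partitions $\Sigma$, side lengths decrease by a fixed ratio $\vartheta$, and $\Delta(x_Q,c\ell(Q))\subset Q\subset\Delta(x_Q,C\ell(Q))$. There are finitely many such systems with the property that every surface ball lies in a cube of comparable size from one of them. We put $B_Q=B(x_Q,A\ell(Q))$, with $A$ a large structural constant.

\begin{lemma}[John--Nirenberg, {\cite[Lemma IV.1.12]{DS93}}]\label{lem:JN}
Let $a_Q\ge0$. Suppose that every cube $R$ has a subset of measure at least $c\sigma(R)$ on which $\sum_{Q\subset R}a_Q1_Q\le C$. Then $\sum_{Q\subset R}a_Q\sigma(Q)\le C'(c,C)\,\sigma(R)$ for all $R$.
\end{lemma}

Chord-arc domains are uniform domains, so the following holds \cite{GN98,BS07}.

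\begin{lemma}[Poincar\'e inequality and extension]\label{lem:ext}
Let $B$ be a boundary ball with $Kr<\diam\Sigma$, and let $v\in W^{1,2}(KB\cap\Omega)$. Then $v|_{B\cap\Omega}$ has an extension $\tilde v\in W^{1,2}(B)$ with
\[
r^{-2}\inf_c\int_B|\tilde v-c|^2+\int_B|\nabla\tilde v|^2\lesssim\int_{KB\cap\Omega}|\nabla v|^2 .
\]
\end{lemma}

Suppose also that $v$ is continuous up to $\Sigma$. Let $v_{y,t}$ and $v_B$ be its averages over $B(y,t)\cap\Omega$ and $B\cap\Omega$. By the Poincar\'e inequality and Fubini, $\int_\Delta|v_{y,t}-v_{y,t/2}|^2d\sigma(y)\lesssim t\int_{KB\cap\Omega}|\nabla v|^2$ for $t\le r$. Telescoping gives the trace inequalities
\begin{equation}\label{eq:trace}
t^{-1}\int_\Delta|v(y)-v_{y,t}|^2d\sigma(y)+r^{-1}\int_\Delta|v-v_B|^2d\sigma\lesssim\int_{KB\cap\Omega}|\nabla v|^2 .
\end{equation}
The same proof works with all averages and solid integrals taken over full balls, by Jerison's Poincar\'e inequality \cite{Je86}. For $\Sigma=W_a$, this version defines traces of $W^{1,2}$ functions.

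\subsection{Uniform rectifiability}

For a boundary ball $B=B(x,r)$ and $a\in\R^m$, set
\[
q_B(a)=\frac1r\inf_c\Big(\fint_\Delta|a\cdot\pi-c|^2d\sigma\Big)^{1/2}\le|a|,\qquad\beta(B)=\beta(x,r)=\min_{|a|=1}q_B(a).
\]
Thus $\beta(B)$ is the normalized $L^2$ distance from $\Delta$ to vertical hyperplanes. Let $n_B$ be a minimizing unit vector.

\begin{definition}[Uniform rectifiability]
$\Sigma$ is \emph{uniformly rectifiable} if there is $C$ such that $\int_\Delta\int_0^r\beta(y,t)^2\frac{dt}t\,d\sigma(y)\le Cr^{N-1}$ for all boundary balls.
\end{definition}

The quadratic form $q_B^2$ has lowest eigenvalue $\beta(B)^2$, and its second eigenvalue is $\gtrsim1$. Indeed, suppose that $q_B(a),q_B(b)\le\eps<1$ for orthonormal $a,b$. Then half of $\Delta$ lies in a set $\{|a\cdot\pi-c|,|b\cdot\pi-c'|\le2\eps r\}$. The $\eps r$-neighborhood of this half has volume $\lesssim\eps^2r^N$. By Ahlfors regularity its volume is also $\gtrsim\eps r^N$, so $\eps\gtrsim1$. Consequently
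\begin{equation}\label{eq:angle}
\dist(a,\R n_B)\lesssim q_B(a)\le\beta(B)|a|+\dist(a,\R n_B).
\end{equation}

\subsection{PDE framework}

Besides interior regularity and Harnack's inequality, we use the standard boundary estimates below. See \cite{CG98} for bounded domains, and \cite{LS14,KM23} for uniform domains that may be unbounded.

\begin{lemma}[Boundary estimates]\label{lem:PDE}
Let $B$ be a boundary ball with $Kr<\diam\Sigma$. Let $v,w$ be harmonic in $KB\cap\Omega$ and vanish continuously on $KB\cap\Sigma$. Let $G$ be the Green function, and let $p\in\Omega\setminus KB$.
\begin{enumerate}
\item $|v|\lesssim(\delta/r)^\kappa\sup_{KB\cap\Omega}|v|$ in $B\cap\Omega$, with $\kappa>0$ structural. The extension of $v$ by zero lies in $W^{1,2}(B)$ and satisfies Caccioppoli's inequality.
\item If $v,w>0$, then $v\lesssim v(A_B)$ and $v/w\approx v(A_B)/w(A_B)$ in $B\cap\Omega$.
\item $\omega^p(\Delta)\approx r^{N-2}G(p,A_B)$, and $\omega^{A_B}(F)\approx\omega^p(F)/\omega^p(\Delta)$ for Borel $F\subset\Delta$.
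\end{enumerate}
\end{lemma}

Let $\Lambda$ be a sufficiently large structural constant. From now on $B_0=B(x_0,r_0)$ denotes a boundary ball with $\Lambda r_0\le\diam\Sigma$, and $p_0\in\Omega\setminus\Lambda B_0$. We write
\[
\Delta_0=B_0\cap\Sigma,\qquad\sigma_0=r_0^{N-1},\qquad\omega=\omega^{p_0},\qquad u=G(p_0,\cdot)1_\Omega .
\]

\begin{definition}[$A_\infty$]\label{def:Ainf}
We write $\omega\in A_\infty(\sigma)$ if for every $\eta>0$ there is $\eta'>0$ such that, for all such $B_0,p_0$ and all Borel $F\subset\Delta_0$,
\[
\omega(F)\le\eta'\omega(\Delta_0)\implies\sigma(F)\le\eta\,\sigma(\Delta_0).
\]
\end{definition}

Both measures are doubling, so this is the usual condition. It is equivalent to mutual absolute continuity together with a reverse H\"older inequality \cite{CF74}.

A boundary ball $B$ is \emph{admissible} if $\sqrt\Lambda\,r\le\diam\Sigma$ and $p_0\notin\sqrt\Lambda B$. All boundary balls in a bounded dilate of $B_0$ are admissible, and we consider no others. The Riesz formula $\int\nabla u\cdot\nabla\zeta=-\int\zeta\,d\omega$ and \eqref{eq:GG} give
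\begin{equation}\label{eq:key}
\int_\Omega(\nabla u-a)\cdot\nabla\zeta=-\int\zeta\,(d\omega-a\cdot\nu\,d\sigma),\qquad a\in\R^m,\ \zeta\in\Lip_c(B).
\end{equation}
Moreover,
\begin{equation}\label{eq:k}
k(B):=\Big(\fint_{B\cap\Omega}|\nabla u|^2\Big)^{1/2}\approx\frac{u(A_B)}r\approx\frac{\omega(\Delta)}{\sigma(\Delta)} .
\end{equation}
Here $k\lesssim u(A_B)/r$ follows from Lemma~\ref{lem:PDE}. The reverse bound follows from the Poincar\'e inequality, since $u$ vanishes on an exterior corkscrew ball. By Harnack's inequality, $k$ takes comparable values on nested balls of comparable size. We put $k_0=k(B_0)$.

\subsection{The coefficients}

Let $a_B=\fint_{B\cap\Omega}\nabla u$. For a scalar or vector measure $\mu$ on $\Sigma$, set
\[
\|\mu\|_B=\sup\Big\{r^{-N/2}\Big|\int\zeta\,d\mu\Big|:\ \zeta\in\Lip_c(B),\ \|\nabla\zeta\|_{L^2(\Omega)}\le1\Big\}.
\]
Testing with a bump function shows that $\|\sigma\|_B\gtrsim1$. Define
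\begin{gather*}
E(B)=\frac1{k(B)}\Big(\fint_{B\cap\Omega}|\nabla u-a_B|^2\Big)^{1/2},\\
\tau(B)^2=\min_{|a|=1}r^{-N}\int_0^r\!\int_\Delta q_{B(y,t)}(a)^2\,d\sigma(y)\,dt,\\
\alpha_\omega(B)=\frac1{k(B)}\min_{\lambda\in\R}\|\omega-\lambda\sigma\|_B,\qquad
\alpha_\nu(B)=\min_{b\in\R^m}\|(\nu-b)\sigma\|_B ,
\end{gather*}
and $\alpha=\alpha_\omega+\alpha_\nu$. Note that $|a_B|^2=(1-E(B)^2)k(B)^2$.

Each $\gamma\in\{\beta,E,\tau,\alpha_\omega,\alpha_\nu\}$ is bounded by a structural constant; for the last two, use \eqref{eq:key} and \eqref{eq:GG}. Each is also \emph{almost monotone}: $\gamma(B')\lesssim\gamma(B)$ whenever $B'\subset B$ have comparable radii. Applying \eqref{eq:trace} to $u-a_B\cdot\pi$, and using \eqref{eq:key} with $a=a_B$, we get
\begin{equation}\label{eq:lower}
q_{B/K}(a_B)\lesssim k(B)E(B),\qquad\beta(B/K)\lesssim E(B),\qquad\alpha_\omega\lesssim E+\alpha_\nu .
\end{equation}

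For a nonempty compact set $F\subset\overline{\Delta_0}$, let $d_F=\dist(\cdot,F)$ and define the sawtooth integral
\[
[\gamma]_F=\int_\Sigma\int_{\{d_F(x)<r<r_0\}}\gamma(x,r)^2\,\frac{dr}r\,d\sigma(x).
\]
If $\gamma$ is bounded, multiplying $r$ by a constant, either in the integrand or in the limits, changes $[\gamma]_F$ by $O(\sigma_0)$. If $\gamma$ is also almost monotone, then for any dyadic system
\begin{equation}\label{eq:disc}
[\gamma]_F+\sigma_0\approx\sum_{Q\in\T_F}\gamma(B_Q)^2\sigma(Q)+\sigma_0,
\end{equation}
where $\T_F=\{Q:Q\cap F\ne\emptyset,\ \ell(Q)\le r_0\}$.

\section{Square function estimates for the boundary data}\label{sec:data}

We first show that $\tau$ measures the energy of the Dirichlet datum, and that it is controlled by $\beta$.

\begin{lemma}[The Dirichlet datum]\label{lem:tau}
\leavevmode
\begin{enumerate}
\item If the unit vector $a$ attains $\tau(B)$, then $q_{B/4}(a)\lesssim\tau(B)$. There is a Lipschitz function $g$ on $B/K$ with $g=a\cdot\pi$ on $\Sigma$ and $\fint_{B/K}|\nabla g|^2\lesssim\tau(B)^2$.
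\item $[\tau]_F\lesssim[\beta]_F+\sigma_0$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The first claim holds because $B/4\subset B(y,t)$ for $y\in\Delta(x,r/4)$ and $t>r/2$. For $p\notin\Sigma$, let $g(p)$ be the average of $a\cdot\pi$ with respect to $(2\delta(p)-d(p,y))^+d\sigma(y)$. Then $|g-a\cdot\pi|\lesssim\delta$. If $\hat p\in\Sigma$ is nearest to $p$, then
\[
|\nabla g(p)|\lesssim q_{B(\hat p,4\delta(p))}(a)\lesssim q_{B(y,t)}(a)
\]
for all $y\in\Delta(\hat p,\delta(p))$ and $5\delta(p)<t<6\delta(p)$. In particular, $g$ extends across $\Sigma$ as a Lipschitz function. To get the energy bound, square this inequality, average over $(y,t)$, and integrate in $p$ using Fubini.

(2) By \eqref{eq:angle}, the angle between the lines $\R n_{B(y,t)}$ and $\R n_{B(y,2t)}$ is $\lesssim\beta(y,2t)$. Summing angles, for $y\in\Delta$ and $t\le r$ we obtain
\[
q_{B(y,t)}(n_{2B})^2\lesssim\Big(\beta(2B)+\sum_{i\ge0,\ 2^it\le r}\beta(y,2^it)\Big)^2
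\lesssim\beta(2B)^2+\sum_{i\ge0,\ 2^it\le r}2^{i/2}\beta(y,2^it)^2 .
\]
Hence $\tau(B)^2\lesssim\beta(2B)^2+r^{-N}\int_0^r\int_\Delta\beta(y,t)^2d\sigma\,dt$. Integrate this over $d_F(x)<r<r_0$. A pair $(y,t)$ occurs only when $r>\max\{t,d_F(y)/2\}$, so the last term contributes at most a constant times
\[
\int_{\{d_F<2r_0\}}\int_0^{r_0}\frac{\beta(y,t)^2}{\max\{t,d_F(y)\}}\,dt\,d\sigma(y)\lesssim[\beta]_F+\sigma_0 .\qedhere
\]
\end{proof}

The Neumann datum is controlled by orthogonality, on sets where
\begin{equation}\label{eq:T}
T^{-1}k_0\le k(x,r)\le Tk_0\qquad\text{for all }x\in F,\ 0<r\le r_0 .
\end{equation}

\begin{lemma}[The Neumann datum]\label{lem:alpha}
For every $F$ we have $[\alpha_\nu]_F\lesssim\sigma_0$. If \eqref{eq:T} holds, then also $[\alpha_\omega]_F\lesssim_T\sigma_0$.
\end{lemma}

\begin{proof}
Let $\mu$ be $\omega/k_0$ or a component of $\nu\sigma$; in the second case put $T=1$. For a cube $P$, let $\mu_P=\mu(P)/\sigma(P)$ and $\zeta_P=\fint_{B_P\cap\Omega}\zeta$. Both $\varrho=\sigma$ and $\varrho=\omega/k(B_P)$ satisfy
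\begin{equation}\label{eq:tr1}
\int_P|\zeta-\zeta_P|\,d\varrho\lesssim\ell(P)^{N/2}\|\nabla\zeta\|_{L^2(KB_P\cap\Omega)} .
\end{equation}
For $\sigma$ this follows from \eqref{eq:trace}. For $\omega$, apply the Riesz formula to $|\zeta-\zeta_P|$ times a cutoff, and use the Poincar\'e inequality.

Fix a dyadic system. Let $\T$ consist of the cubes that meet $F$ and have side length at most $Cr_0$, with $C$ large. Let $\mathcal S$ consist of the children of cubes in $\T$ that are not in $\T$. Then $|\mu_P|\lesssim T$ on $\T\cup\mathcal S$. With $P'$ running over the children of $P$, define
\begin{align*}
b_P&=\textstyle\sum_{P'}(\mu_{P'}-\mu_P)\sigma|_{P'},&d_P&=\max_{P'}|\mu_{P'}-\mu_P|&&(P\in\T),\\
b_P&=(\mu-\mu_P\sigma)|_P,&d_P&=T&&(P\in\mathcal S).
\end{align*}
Martingale differences are orthogonal and the cubes of $\mathcal S$ are disjoint, so $\sum d_P^2\sigma(P)\lesssim T^2\sigma_0$. Each $b_P$ has total mass zero. Thus \eqref{eq:tr1} gives
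\[
\Big|\int\zeta\,db_P\Big|\lesssim d_P\,\ell(P)^{N/2}\|\nabla\zeta\|_{L^2(KB_P\cap\Omega)}.
\]

Given $(x,r)$ with $d_F(x)<r<r_0$, choose a system and a cube $Q\supset\Delta(x,r)$ with $\ell(Q)\approx r$. Then $Q\in\T$, and $(\mu-\mu_Q\sigma)|_Q=\sum_{P\subset Q}b_P$ when tested against Lipschitz functions. The balls $KB_P$ of one generation have bounded overlap. Applying Cauchy--Schwarz within each generation, and then across generations, we get
\[
\|\mu-\mu_Q\sigma\|_{B(x,r)}^2\lesssim\frac1{\sigma(Q)}\sum_{P\subset Q}\Big(\frac{\ell(P)}{\ell(Q)}\Big)^{1/2}d_P^2\,\sigma(P).
\]
The pairs $(x,r)$ assigned to $Q$ have $d\sigma\,dr/r$ measure $\lesssim\sigma(Q)$. Summing over $Q$ and over the systems gives the bound $CT^2\sigma_0$. For $\alpha_\omega$, it remains to note that $k(x,r)\gtrsim k_0/T$ in the region of integration.
\end{proof}

\section{Decay of the excess}\label{sec:decay}

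The goal of this section is the following estimate.

\begin{proposition}[Either datum controls the excess]\label{prop:excess}
For every $F$,
\[
[E]_F\lesssim[\min\{\tau,\alpha\}]_F+\sigma_0 .
\]
\end{proposition}

We shall argue by compactness. Sequences of domains always have a common constant $M$. They are normalized by left translations and dilations, so that the ball under study is $B_1$.

\subsection{Blow-up at flat scales}

The limit problems have smooth solutions. The next lemma is of the type found in \cite{KN65}, and we prove it in the Appendix.

\begin{lemma}[Regularity in a half-space]\label{lem:half}
Let $H=H_a$, and let $v\in W^{1,2}(H\cap B_1)$ be harmonic. Assume one of the following:
\begin{itemize}
\item[(D)] the extension of $v$ by zero lies in $W^{1,2}(B_1)$;
\item[(N)] $\int_H\nabla v\cdot\nabla\zeta=0$ for all $\zeta\in C_c^\infty(B_1)$.
\end{itemize}
Then $v$ is $C^2$ in $\overline H\cap B_c$. There, $|\nabla v|$ and the Lipschitz constant of $\nabla v$ are at most $C\|\nabla v\|_{L^2(H\cap B_1)}$. The constants $c,C$ depend only on $\G$.
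\end{lemma}

Suppose that $\beta_j(B_1)\to0$ for a sequence $\Omega_j$. Then, along a subsequence, there is a unit vector $a$ such that for each $\eta>0$ and all large $j$,
\begin{equation}\label{eq:flat}
\{a\cdot\pi>\eta\}\cap B_c\subset\Omega_j\cap B_c\subset\{a\cdot\pi>-\eta\},
\end{equation}
with $c$ structural. Indeed, lower Ahlfors regularity places $\Sigma_j\cap B_{1/2}$ in the slab $\{|a\cdot\pi|\le\eta\}$. Choose $c$ so that the convex hull of $B_c$ lies in $B_{1/2}$. The two parts of this hull outside the slab are connected and miss $\Sigma_j$. By the corkscrew conditions, one lies in $\Omega_j$ and the other in its exterior.

\begin{lemma}[Compactness]\label{lem:comp}
Suppose that $\beta_j(B_1)\to0$. Let $v_j\in W^{1,2}(\Omega_j\cap B_1)$ be harmonic and continuous up to $\Sigma_j$, with $\|\nabla v_j\|_{L^2(\Omega_j\cap B_1)}\le1$. Assume one of the following:
\begin{itemize}
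\item[(D)] $v_j=g_j$ on $\Sigma_j\cap B_1$, where $g_j$ is Lipschitz and $\|\nabla g_j\|_{L^2(B_1)}\to0$;
\item[(N)] $|\int_{\Omega_j}\nabla v_j\cdot\nabla\zeta|\le o(1)\|\nabla\zeta\|_{L^2(\Omega_j)}$, uniformly in $\zeta\in\Lip_c(B_1)$.
\end{itemize}
Then, along a subsequence, $1_{\Omega_j}\nabla v_j\to1_H\nabla v$ strongly in $L^2(B_{c_1})$. Here $c_1$ is structural, $H=H_a$, and $\nabla v$ is bounded and Lipschitz on $\overline H\cap B_{c_1}$ with structural bounds. In case (D), $1_Hv$ is the $L^2$ limit of $1_{\Omega_j}(v_j-g_j)$.
\end{lemma}

\begin{proof}
We work in a small ball of structural radius, where \eqref{eq:flat} holds. Let $\varphi\ge0$ be smooth and supported there.

In case (N), subtract constants and extend $v_j$ by Lemma~\ref{lem:ext}. A subsequence of the extensions converges weakly in $W^{1,2}$ and strongly in $L^2$ to some $v$. Since $1_{\Omega_j}\to1_H$ a.e., we have $1_{\Omega_j}\nabla v_j\rightharpoonup1_H\nabla v$, and $v$ satisfies (N) of Lemma~\ref{lem:half}. The extensions show that $v_j\varphi$ and $v\varphi$ are legitimate test functions. Hence
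\begin{equation}\label{eq:energy}
\int_{\Omega_j}\varphi|\nabla v_j|^2=-\int_{\Omega_j}v_j\nabla v_j\cdot\nabla\varphi+o(1)\longrightarrow-\int_Hv\nabla v\cdot\nabla\varphi=\int_H\varphi|\nabla v|^2 .
\end{equation}

In case (D), the functions $w_j=1_{\Omega_j}(v_j-g_j)$ have bounded energy and vanish on exterior corkscrew balls. So they are bounded in $W^{1,2}$, and $\nabla w_j-1_{\Omega_j}\nabla v_j\to0$ in $L^2$. A weak limit $v$ vanishes outside $H$ and is harmonic in $H$. Testing with $w_j\varphi\in W_0^{1,2}(\Omega_j)$ and $v\varphi\in W^{1,2}_0(H)$ gives \eqref{eq:energy}, with $w_j\nabla v_j$ in place of $v_j\nabla v_j$.

In both cases, weak convergence and convergence of the energies give strong convergence. Lemma~\ref{lem:half} gives the bounds on $\nabla v$.
\end{proof}

\begin{lemma}[Improvement of flatness]\label{lem:decay}
There are structural $c_0,\theta_0>0$ with the following property. For each $\theta\le\theta_0$ there are $\eps_0,C_0>0$ such that, if $B=B(x,r)$ and $E(B)\le\eps_0$, then
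\[
E(y,\theta r)\le\tfrac12E(B)+C_0\min\{\tau(B),\alpha(B)\},\qquad y\in\Delta(x,c_0r).
\]
\end{lemma}

\begin{proof}
Suppose not. Then there is a sequence with $B=B_1$, $k_j(B)=1$ and $E_j:=E_j(B)\to0$, for which
\[
E_j(y_j,\theta)>\tfrac12E_j+j\min\{\tau_j,\alpha_j\}.
\]
Since $E_j(y_j,\theta)\lesssim_\theta E_j$, we have $E_j>0$ and $\min\{\tau_j,\alpha_j\}=o(E_j)$. By \eqref{eq:lower}, $\beta_j(B/K)\to0$. Let $a_j$ be the mean of $\nabla u_j$ on $B\cap\Omega_j$, so that $|a_j|\to1$.

We shall find $a_j'$ with $|a_j'-a_j|\lesssim E_j$ such that Lemma~\ref{lem:comp} applies, on $B/K$ and up to a structural factor, to
\[
v_j=(u_j-a_j'\cdot\pi)/E_j .
\]
Along a subsequence, one of two cases occurs.

\textbf{Case 1: $\tau_j=o(E_j)$.} Let the unit vector $e_j$ attain $\tau_j$. By \eqref{eq:lower} and Lemma~\ref{lem:tau}, both $q_{B/K}(a_j)$ and $q_{B/K}(e_j)$ are $\lesssim E_j$. By \eqref{eq:angle}, after changing the sign of $e_j$ if necessary, $a_j'=|a_j|e_j$ satisfies $|a_j'-a_j|\lesssim E_j$. On $\Sigma_j$ we have $v_j=-|a_j|e_j\cdot\pi/E_j$. Lemma~\ref{lem:tau} extends this datum with gradient of $L^2$ norm $\lesssim\tau_j/E_j\to0$. So (D) holds.

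\textbf{Case 2: $\alpha_j=o(E_j)$.} Let $\lambda_j$ and $b_j$ attain $\alpha_\omega$ and $\alpha_\nu$. Testing $\omega_j-\lambda_j\sigma_j$ with a bump and using \eqref{eq:k} gives $\lambda_j\approx1$. By \eqref{eq:key} and the triangle inequality, $\|(\lambda_j-a_j\cdot b_j)\sigma_j\|_B\lesssim E_j$. Hence $|\lambda_j-a_j\cdot b_j|\lesssim E_j$, and in particular $|b_j|\gtrsim1$. Set
\[
a_j'=a_j+(\lambda_j-a_j\cdot b_j)\,b_j/|b_j|^2 .
\]
Then $|a_j'-a_j|\lesssim E_j$ and $a_j'\cdot b_j=\lambda_j$. Therefore
\[
\omega_j-a_j'\cdot\nu_j\sigma_j=(\omega_j-\lambda_j\sigma_j)-a_j'\cdot(\nu_j-b_j)\sigma_j
\]
has norm $\lesssim\alpha_j$. By \eqref{eq:key}, (N) holds.

\textbf{Conclusion.} We may assume that $y_j\to y$. If $c_0$ and $\theta_0$ are small, Lemma~\ref{lem:comp} gives
\[
\Big(\fint_{B(y_j,\theta)\cap\Omega_j}|\nabla u_j-a_j'-E_j\nabla v(y)|^2\Big)^{1/2}\le(C\theta+o(1))E_j,
\]
with $C$ structural. In particular $k_j(y_j,\theta)\to1$, so $E_j(y_j,\theta)\le(C\theta+o(1))E_j$. This is a contradiction once $C\theta_0<1/2$.
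\end{proof}

\subsection{Reaching a flat scale}

\begin{lemma}[Every ball contains a flat ball]\label{lem:porous}
For each $\eps>0$ there is $c(\eps)>0$ such that every admissible ball of radius $r$ contains a boundary ball $B'$ of radius at least $c(\eps)r$ with $E(B')\le\eps$.
\end{lemma}

\begin{proof}
\textbf{Step 1: the same statement for $\beta$.} Suppose that, for each $j$, no boundary ball of $\Omega_j$ in $B_1$ of radius at least $1/j$ has $\beta\le\eps$. By compactness in $BV$ \cite{GN96}, we may assume that $1_{\Omega_j}\to1_U$ in $L^1_{\rm loc}$, where $U$ has locally finite perimeter. By the corkscrew conditions, $1_U$ is not a.e.\ constant near $0$.

Ambrosio, Kleiner and Le Donne \cite[Theorem 1.2]{AKL09} proved that, at perimeter-a.e.\ point of such a set, some sequence of blow-ups converges in $L^1_{\rm loc}$ to a vertical half-space. So there is $x\in B_{1/2}$, in the support of the perimeter, with the following property. For each $\eta>0$ there are a small $t$ and a half-space $xH_a$ such that, for large $j$, the sets $\Omega_j$ and $xH_a$ differ in $B(x,4t)$ by volume at most $\eta t^N$.

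Let $y\in\Sigma_j\cap B(x,2t)$ lie at distance $\rho$ from $xW_a$. The ball $B(y,\rho)$ lies on one side of $xW_a$ and contains corkscrew balls of both kinds. Hence $\rho\lesssim\eta^{1/N}t$. Also, $x$ is a limit of points $x_j\in\Sigma_j$. Thus $\beta_j(x_j,t)\lesssim\eta^{1/N}$ for large $j$, which is a contradiction when $\eta$ is small.

\textbf{Step 2: from $\beta$ to $E$.} It now suffices to prove that, if $\beta_j(B_1)\to0$, then $\limsup E_j(B_\theta)\lesssim\theta$ for all small $\theta$. Normalize $k_j(B_1)=1$, and apply Lemma~\ref{lem:comp} to $v_j=u_j$ with $g_j=0$. The limit $v$ is nonnegative. By \eqref{eq:k}, its energy is comparable to $1$ on balls at $0$ of structural radius. Lemma~\ref{lem:PDE}(2), applied in $H_a$ to $v$ and $a\cdot\pi$, gives $v\gtrsim a\cdot\pi$ near $0$. So $|\nabla v(0)|\gtrsim1$. Since $\nabla v$ is Lipschitz and the gradients converge strongly, the claim follows.
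\end{proof}

\subsection{Proof of Proposition~\ref{prop:excess}}

Write $\gamma=\min\{\tau,\alpha\}$. Keep only every $n$-th generation of a dyadic system, so that its ratio $\theta$ is at most $\theta_0$. Take $A$ so large that $Q\subset c_0B_Q$, and abbreviate $E(Q)=E(B_Q)$, $\gamma(Q)=\gamma(B_Q)$. Call $Q$ \emph{good} if $E(Q)\le\eps_0$, and \emph{bad} otherwise. By Lemma~\ref{lem:decay},
\begin{equation}\label{eq:child}
E(Q')\le\tfrac12E(Q)+C_0\gamma(Q)\qquad\text{for each child $Q'$ of a good cube $Q$.}
\end{equation}

\textbf{Step 1: the bad cubes pack.} Divide the bad cubes of $\T_F$ into maximal clusters, connected through the parent-child relation. By Lemma~\ref{lem:porous} and almost monotonicity, every cube has a good descendant within a structural number $n_0$ of generations. If the cube belongs to a cluster, then neither that descendant nor any cube below it does. So the measure covered by a cluster decreases by a fixed factor every $n_0$ generations. The sum of $\sigma(Q)$ over a cluster is therefore at most a constant times the measure of its top cube.

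A top cube is either maximal in $\T_F$ or the child of a good cube $Q$. In the second case, \eqref{eq:child} forces $\gamma(Q)\ge\eps_0/(2C_0)$. Hence
\[
\sum_{Q\in\T_F\text{ bad}}\sigma(Q)\lesssim\sigma_0+\sum_{Q\in\T_F}\gamma(Q)^2\sigma(Q).
\]

\textbf{Step 2: summation.} Since $E\le1$, every child $Q'$ of a cube $Q$ satisfies
\[
E(Q')^2\le\tfrac12E(Q)^2+2C_0^2\gamma(Q)^2+1_{\{Q\text{ bad}\}}.
\]
Multiply by $\sigma(Q')$, sum over finitely many generations of $\T_F$, and absorb the first term on the right. Step 1 and \eqref{eq:disc} complete the proof. \qed

\section{Comparing harmonic measure with the \texorpdfstring{$\beta$}{beta}-numbers}\label{sec:compare}

Let $f$ be the density of the absolutely continuous part of $\omega$. The next lemma uses a cancellation: to first order, passing to a finer scale does not change the mean of the logarithm of the density.

\begin{lemma}[Entropy bound]\label{lem:entropy}
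For every $F$, $\displaystyle\int_F\log^+(k_0/f)\,d\sigma\lesssim[\alpha_\omega]_F+\sigma_0$.
\end{lemma}

\begin{proof}
Normalize $k_0=1$. Put $r_j=2^{-j}r_0$ and $\alpha_j(x)=\alpha_\omega(x,r_j)$.

\textbf{Step 1: smoothing.} We use Coifman's approximate identity \cite{DJS85}. With $\eta(x,y)=(r_j/8-d(x,y))^+$, let
\begin{gather*}
h(x)^{-1}=\int\eta(x,y)\,d\sigma(y),\qquad w(z)^{-1}=\int\eta(z,y)h(y)\,d\sigma(y),\\
s_j(x,y)=h(x)h(y)\int\eta(x,z)w(z)\eta(z,y)\,d\sigma(z).
\end{gather*}
The kernel $s_j$ is symmetric, has integral $1$ in each variable, and vanishes for $d(x,y)\ge r_j/4$. It is $\lesssim r_j^{1-N}$, and $\approx r_j^{1-N}$ for $d(x,y)\le cr_j$. It is Lipschitz in each variable with constant $\lesssim r_j^{-N}$. The function $s_j(y,\cdot)-s_j(y',\cdot)$ is Lipschitz with constant $\lesssim r_j^{-N-1}d(y,y')$.

Let $f_j(x)=\int s_j(x,y)\,d\omega(y)$, so that $f_j(x)\approx k(x,r_j)$. Suppose that $\psi$ is supported in $\Delta(x,r_j/2)$ and that $|\psi|+r_j\Lip\psi\le r_j^{1-N}$. Extend $\psi$ to $\G$, and test the definition of $\alpha_\omega$ with both $\psi$ and $s_j(x,\cdot)$. This gives
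\begin{equation}\label{eq:test}
\Big|\int\psi\,(d\omega-f_j(x)\,d\sigma)\Big|\lesssim\alpha_j(x)f_j(x).
\end{equation}
In particular, $|f_{j+1}-f_j|\lesssim\alpha_jf_j$, and $f_j$ has Lipschitz constant $\lesssim\alpha_j(x)f_j(x)/r_j$ on $\Delta(x,r_j/4)$.

\textbf{Step 2: one change of scale.} Let $\zeta_j=\min\{1,(2-d_F/r_j)^+\}$. Define the subsets $U_j=\{d_F\le4r_j\}$ and $Z_j=\{r_j/4\le d_F\le4r_j\}$ of $\Sigma$. Put $g=\zeta_{j+1}/f_j$ and $D=s_{j+1}-s_j$. On $\Delta(x,r_j/4)$, the function $g$ vanishes unless $x\in U_j$, and its Lipschitz constant is $\lesssim(\alpha_j(x)+1_{Z_j}(x))/(r_jf_j(x))$.

Since $D$ has integral zero in $x$,
\[
\int g\,(f_{j+1}-f_j)\,d\sigma=\iint D(x,y)\big(g(x)-g(y)\big)\,d\omega(y)\,d\sigma(x).
\]
By \eqref{eq:test}, replacing $d\omega(y)$ with $f_j(x)\,d\sigma(y)$ produces an error at most a constant times
\[
\mathcal E_j:=\int_{U_j}\alpha_j^2\,d\sigma+\sigma(Z_j).
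\]
By the symmetry of $D$, the resulting integral equals
\[
\frac12\iint D(x,y)\big(g(x)-g(y)\big)\big(f_j(x)-f_j(y)\big)\,d\sigma(y)\,d\sigma(x),
\]
which is also $O(\mathcal E_j)$. As $\log(f_{j+1}/f_j)=(f_{j+1}-f_j)/f_j+O(\alpha_j^2)$, we obtain
\[
\int\zeta_{j+1}(\log f_{j+1}-\log f_j)\,d\sigma\ge-C\mathcal E_j .
\]

\textbf{Step 3: summation.} The sets $Z_j$ have bounded overlap, so $\sum\mathcal E_j\lesssim[\alpha_\omega]_F+\sigma_0$. Summation by parts gives
\[
\int\zeta_n\log f_n\,d\sigma\ge\int\zeta_0\log f_0\,d\sigma-\sum_{j<n}\int(\zeta_j-\zeta_{j+1})\log f_j\,d\sigma-C\sum_j\mathcal E_j .
\]
The first term on the right is $O(\sigma_0)$, because $f_0\approx1$. Since $\log f_j\le f_j$, the first sum is at most $\sum\omega(Z_j)\lesssim\sigma_0$. Similarly, $\int\zeta_n\log^+f_n\,d\sigma\lesssim\sigma_0$. Therefore
\[
\int_F\log^+(1/f_n)\,d\sigma\lesssim[\alpha_\omega]_F+\sigma_0.
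\]
By Lebesgue differentiation, $\limsup f_n\lesssim f$ a.e. Fatou's lemma finishes the proof.
\end{proof}

\begin{proposition}[Two-way comparison]\label{prop:two}
Let $F\subset\overline{\Delta_0}$ be compact and nonempty.
\begin{enumerate}
\item $\int_F\log^+(k_0/f)\,d\sigma\lesssim[\beta]_F+\sigma_0$.
\item If \eqref{eq:T} holds, then $[\beta]_F\lesssim_T\sigma_0$.
\end{enumerate}
\end{proposition}

\begin{proof}
By \eqref{eq:lower}, Lemma~\ref{lem:alpha}, Proposition~\ref{prop:excess} and Lemma~\ref{lem:tau},
\[
[\alpha_\omega]_F\lesssim[E]_F+\sigma_0\lesssim[\tau]_F+\sigma_0\lesssim[\beta]_F+\sigma_0 .
\]
So (1) follows from Lemma~\ref{lem:entropy}. For (2), use the other datum in Proposition~\ref{prop:excess}:
\[
[\beta]_F\lesssim[E]_F+\sigma_0\lesssim[\alpha]_F+\sigma_0\lesssim_T\sigma_0 .\qedhere
\]
\end{proof}

\begin{lemma}[$A_\infty$ provides big pieces]\label{lem:big}
If $\omega\in A_\infty(\sigma)$, there is $T$ such that every $\Delta_0$ contains a compact set $F$ satisfying \eqref{eq:T} and $\sigma(F)\ge\sigma(\Delta_0)/2$.
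\end{lemma}

\begin{proof}
We use \eqref{eq:k} and the Vitali covering lemma. The points of $\Delta_0$ at which the upper bound in \eqref{eq:T} fails for some $r$ lie in a set of $\sigma$-measure $\lesssim\sigma_0/T$. Those at which the lower bound fails lie in a set of $\omega$-measure $\lesssim\omega(\Delta_0)/T$. For large $T$, this set has small $\sigma$-measure by Definition~\ref{def:Ainf}. Inner regularity provides $F$.
\end{proof}

\section{CME is equivalent to \texorpdfstring{$A_\infty$}{A-infinity}}\label{sec:CME}

\begin{proposition}[CME $\iff A_\infty$]\label{prop:CME}
In a chord-arc domain, CME holds if and only if $\omega\in A_\infty(\sigma)$.
\end{proposition}

\begin{proof}
\textbf{Step 1: $A_\infty$ implies CME.} Let $v$ be harmonic with $|v|\le1$. Let $B$ be admissible, and let $\varphi$ be a cutoff for $B$ supported in $2B$. For $t>0$, the function $u_t=(u-t)^+$ is subharmonic in $2B$, and $u_t\varphi^2$ has compact support in $\Omega$. The sub-Laplacian of $v^2$ is $2|\nabla v|^2$, so
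\[
2\int|\nabla v|^2u_t\varphi^2=-\int\nabla(v^2\varphi^2)\cdot\nabla u_t+\int v^2\nabla\varphi^2\cdot\nabla u_t-\int u_t\nabla v^2\cdot\nabla\varphi^2 .
\]
By subharmonicity, the first term on the right is at most $-\int\nabla\varphi^2\cdot\nabla u_t$. Hence the first two terms are $\lesssim k(B)r^{N-1}$. The third is at most $\int|\nabla v|^2u_t\varphi^2+Ck(B)r^{N-1}$. Letting $t\to0$ gives
\begin{equation}\label{eq:vu}
\int_{B\cap\Omega}|\nabla v|^2u\lesssim k(B)r^{N-1}.
\end{equation}

For a cube $Q$, let
\[
\mathcal W_Q=\{q\in\Omega:\vartheta\ell(Q)<\delta(q)=\dist(q,Q)\le\ell(Q)\},\qquad a_Q=\frac1{\sigma(Q)}\int_{\mathcal W_Q}|\nabla v|^2\delta .
\]
These regions have bounded overlap and cover the part of $\Omega$ near $\Sigma$. By interior estimates, $a_Q\lesssim1$.

Given a small cube $R$, choose $\Delta_0\subset R$ with $r_0\approx\ell(R)$, and take $F$ from Lemma~\ref{lem:big}. For $Q\in\T_F$ we have $u\gtrsim k_0\delta/T$ on $\mathcal W_Q$. So \eqref{eq:vu} gives $\sum_{\T_F}a_Q\sigma(Q)\lesssim T\sigma_0$. By Chebyshev's inequality, the hypothesis of Lemma~\ref{lem:JN} holds, and CME follows for small balls. Balls of radius comparable to $\diam\Sigma$ are handled by covering and interior estimates.

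\textbf{Step 2: CME implies $A_\infty$.} By doubling, it suffices to check Definition~\ref{def:Ainf} with $\Delta_0$ replaced by a cube $R$ of comparable size. By outer regularity, we may assume that $F\subset R$ is a union of cubes. Let $L$ be a large constant, and suppose that $\omega(F)\le L^{-n-1}\omega(R)$. We shall show that $\sigma(F)\lesssim\sigma(R)/(n-1)$.

For $1\le l\le n$, let $\mathcal S_l$ be the family of maximal cubes $S\subset R$ with $\omega(F\cap S)>L^{l-n-1}\omega(S)$, and let $O_l$ be their union. Then $F\subset O_n\subset\dots\subset O_1$. Maximality and doubling give
\[
\omega(O_{l+1}\cap S)\le L^{n-l}\omega(F\cap S)\le CL^{-1}\omega(S),\qquad S\in\mathcal S_l,\ l<n .
\]
The sets $S\setminus O_{l+1}$ are pairwise disjoint. Put $v_S(q)=\omega^q(S\setminus O_{l+1})$.

Let $A_S$ be a corkscrew point for $B(x_S,\eta\ell(S))$. Let $A_S'$ be one for $B(x_S',\eta\ell(S))$, where $x_S'\in\Sigma$ satisfies $\dist(x_S',S)\approx\ell(S)$. By Lemma~\ref{lem:PDE} and Harnack's inequality,
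\[
v_S(A_S)\ge1-C\eta^\kappa-C_\eta/L,\qquad v_S(A_S')\le C\eta^\kappa .
\]
Fix $\eta$ and then $L$ so that $v_S(A_S)-v_S(A_S')\ge1/2$. Interior estimates along a Harnack chain give
\[
\int_{\mathcal V_S}|\nabla v_S|^2\delta\gtrsim\sigma(S),\qquad\mathcal V_S=\{q\in\Omega\cap B(x_S,C\ell(S)):\delta(q)\ge c\ell(S)\}.
\]
For any signs $\epsilon_S$, every finite sum $\sum\epsilon_Sv_S$ is bounded by $1$. Apply CME to it in a ball of radius $C\ell(R)$, and average over the signs. This gives $\sum_S\int_{\mathcal V_S}|\nabla v_S|^2\delta\lesssim\sigma(R)$. Therefore
\[
(n-1)\sigma(F)\le\sum_{l<n}\sum_{S\in\mathcal S_l}\sigma(S)\lesssim\sigma(R).\qedhere
\]
\end{proof}

\section{Uniform rectifiability in groups without an \texorpdfstring{$\Hh^1$}{H1} quotient}\label{sec:UR}

Throughout this section, $\Hh^1$ is not a quotient of $\G$. The hypothesis is used only through the next lemma; compare \cite{LNPV25}.

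\begin{lemma}[Vertical hyperplanes are horizontally generated]\label{lem:alg}
For every unit vector $a$, the subspace $a^\perp\subset V_1$ generates the Lie algebra of $W_a$.
\end{lemma}

\begin{proof}
Suppose that a nonzero functional $\lambda$ on $V_2$ annihilates $[a^\perp,a^\perp]$. The skew form $\lambda([\cdot,\cdot])$ on $V_1$ is nonzero and vanishes on a hyperplane. So it equals $\xi\wedge\xi'$ for two independent functionals $\xi,\xi'$. The map given by $(\xi,\xi')$ on $V_1$, by $\lambda$ on $V_2$ and by zero on the other layers is then a graded homomorphism onto the Heisenberg algebra. This is excluded, so $[a^\perp,a^\perp]=V_2$.

Let $\mathfrak h$ be the subalgebra generated by $a^\perp$. Since $[a,a^\perp]\subset V_2\subset\mathfrak h$, the derivation $[a,\cdot]$ preserves $\mathfrak h$. Thus $\mathfrak h+\R a$ is a subalgebra containing $V_1$, and is the whole Lie algebra. As $\mathfrak h$ lies in the Lie algebra of $W_a$, which has codimension one, the two coincide.
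\end{proof}

\begin{lemma}[The normal controls flatness]\label{lem:normal}
There is a structural $c_*>0$ such that, for every $\eps>0$ and every admissible $B$,
\[
\beta(c_*B)\le\eps\,\tau(B)+C_\eps\,\alpha_\nu(B).
\]
\end{lemma}

\begin{proof}
In this proof, ``near $0$'' means in a ball at $0$ whose radius is structural, and in particular independent of $\eps$. The radius shrinks finitely many times, and $c_*$ is smaller than all of its values.

If the lemma fails for some $\eps$, there is a sequence with $B=B_1$ and
\[
\beta_j:=\beta_j(B_{c_*})>\eps\tau_j+j\,\alpha_{\nu,j}.
\]
Let $m_j\in\R^m$ attain $\alpha_{\nu,j}$. These vectors are bounded. Passing to a subsequence, we may assume that $m_j\to m_\infty$, $\sigma_j\rightharpoonup\sigma_\infty$, and $1_{\Omega_j}\to1_U$ in $L^1_{\rm loc}$.

\textbf{Step 1: the limit is a half-space.} Since $\alpha_{\nu,j}\to0$, we have $\nabla1_U=m_\infty\sigma_\infty$ in $B_1$. By the corkscrew conditions, $U$ and its complement both have positive measure in every ball centered at $0$. So $m_\infty\ne0$. Let $a=m_\infty/|m_\infty|$.

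The fields $X_b$ with $b\perp a$ annihilate $1_U$, and hence so do their commutators. By Lemma~\ref{lem:alg}, near $0$ the function $1_U$ depends only on $a\cdot\pi$. It is nondecreasing in this variable, so $U=H_a$ near $0$.

As in Step 1 of Lemma~\ref{lem:porous}, $\Sigma_j$ lies in arbitrarily thin slabs around $W_a$ near $0$. Thus \eqref{eq:flat} holds, $\beta_j\to0$, and $\tau_j\le\beta_j/\eps\to0$. Write $\nabla1_{H_a}=a\varrho$, where $\varrho$ is a Haar measure on $W_a$. Near $0$, $\sigma_\infty$ is a positive multiple of $\varrho$.

\textbf{Step 2: the normalized height.} Let $a_j$ attain $\tau_j$. By Lemma~\ref{lem:tau} and \eqref{eq:angle}, we may choose signs so that $a_j\to a$. There are constants $t_j\to0$ such that $\ell_j=a_j\cdot\pi-t_j$ has norm $\lesssim\tau_j$ in $L^2(\sigma_j|_{B_{1/4}})$.

By Lemma~\ref{lem:tau} and \eqref{eq:trace}, there are Lipschitz functions $g_j$, equal to $\ell_j/\beta_j$ on $\Sigma_j$, whose $W^{1,2}$ norms near $0$ are $\lesssim1/\eps$. We may assume that $g_j\to g$ weakly in $W^{1,2}$ and strongly in $L^2$.

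\textbf{Step 3: the trace of $g$ on $W_a$ is affine.} Fix $b\perp a$, and choose $b_j\perp a_j$ with $b_j\to b$. Let $\chi$ be a smooth cutoff supported where $g$ is defined, with $\chi=1$ near $0$. For a smooth $\zeta$ supported in a smaller ball, define
\[
\psi_j(p)=\chi(p)\int_0^1(X_{b_j}\zeta)\big(p\exp(-t\ell_j(p)a_j)\big)\,dt .
\]
Then $X_{a_j}(\ell_j\psi_j)=X_{b_j}\zeta$ in a fixed thin slab around $W_a$. Moreover, $\psi_j$ converges smoothly to a function $\psi$ that equals $X_b\zeta$ on $W_a$.

Both $X_{a_j}(\ell_j\psi_j)$ and $X_{b_j}\zeta$ have integral zero over $\{\ell_j>0\}$. On their supports and for large $j$, this half-space agrees with $\Omega_j$ outside the slab. So the two functions have the same integral over $\Omega_j$. Using \eqref{eq:GG} and $\ell_j=\beta_jg_j$ on $\Sigma_j$, we obtain
\[
\int_{\Omega_j}X_{a_j}(g_j\psi_j)=\frac1{\beta_j}\int_{\Omega_j}X_{b_j}\zeta
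=-\frac1{\beta_j}\int\zeta\,b_j\cdot\nu_j\,d\sigma_j=-\frac{b_j\cdot m_j}{\beta_j}\int\zeta\,d\sigma_j+o(1).
\]
The last step uses $\alpha_{\nu,j}=o(\beta_j)$. The left side converges to
\[
\int_{H_a}X_a(g\psi)=-\int gX_b\zeta\,d\varrho.
\]
Taking for $\zeta$ a positive bump shows that $b_j\cdot m_j/\beta_j$ converges. Hence, near $0$, the distribution $X_b(g|_{W_a})$ is constant.

This holds for every $b\perp a$, and the constant depends linearly on $b$. So there is an affine function $\ell$ such that all these fields annihilate $(g-\ell)|_{W_a}$. By Lemma~\ref{lem:alg}, this function is constant near $0$. Adjusting $\ell$, we may assume that it vanishes.

\textbf{Step 4: contradiction.} Let $h_j=g_j-\ell$ and $h=g-\ell$. Let a superscript $t$ denote the average over $B(\cdot,t)$. By \eqref{eq:trace}, near $0$ we have
\[
\|h_j-h_j^t\|_{L^2(\sigma_j)}\lesssim t^{1/2}/\eps,\qquad\|h^t\|_{L^2(\varrho)}\lesssim t^{1/2}/\eps,
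\]
the second bound because $h$ has zero trace. For fixed $t$, $h_j^t$ converges uniformly to the continuous function $h^t$. Letting $j\to\infty$ and then $t\to0$ gives $\|h_j\|_{L^2(\sigma_j|_{B_{c_*}})}\to0$.

Thus the affine functions $\ell_j-\beta_j\ell$ have norm $o(\beta_j)$ in $L^2(\sigma_j|_{B_{c_*}})$. Their gradients tend to a unit vector. This gives $\beta_j=o(\beta_j)$, which is absurd.
\end{proof}

\begin{theorem}[Chord-arc boundaries are uniformly rectifiable]\label{th:UR}
If $\Hh^1$ is not a quotient of $\G$, then the boundary of every chord-arc domain in $\G$ is uniformly rectifiable, with a structural bound.
\end{theorem}

\begin{proof}
Let $F\subset\Delta_0$ be finite. Then $[\beta]_F<\infty$, because $\log(r_0/d_F)$ is locally $\sigma$-integrable. Lemmas~\ref{lem:normal}, \ref{lem:tau} and~\ref{lem:alpha} give
\[
[\beta]_F\le C\sigma_0+2\eps^2[\tau]_F+2C_\eps^2[\alpha_\nu]_F\le C\eps^2[\beta]_F+C'_\eps\sigma_0,
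\]
with $C$ independent of $\eps$. For small $\eps$, this yields $[\beta]_F\lesssim\sigma_0$. Now let $F$ increase to a dense subset of $\Delta_0$, and use monotone convergence. Balls of radius comparable to $\diam\Sigma$ are handled by covering, since $\beta\le1$.
\end{proof}

\section{Construction of a graph with infinite Jones function}\label{sec:example}

Realize $\Hh^1$ as $\R^3$ with the product
\[
(x,y,t)(x',y',t')=(x+x',\,y+y',\,t+t'+xy').
\]
The horizontal fields are $\partial_x$ and $\partial_y+x\partial_t$, and $N=4$. The distance between $(x,y,t)$ and $(x',y',t')$ is comparable to $|x'-x|+|y'-y|+|t'-t-x(y'-y)|^{1/2}$.

\begin{proposition}[An example in $\Hh^1$]\label{prop:example}
There is an intrinsic Lipschitz domain $\{x>\phi(y,t)\}$ in $\Hh^1$ on whose boundary $J=\infty$ holds $\sigma$-a.e.
\end{proposition}

\begin{proof}
Write $z=(y,t)$ and $\mathcal D\phi=\partial_y\phi+\phi\,\partial_t\phi$. We shall add oscillations that contribute $b^2$ to the Jones function and change $\mathcal D\phi$ by $O(b^2)$. These changes are almost orthogonal, so about $b^{-2}$ of them alter $\mathcal D\phi$ very little.

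\textbf{Step 1: reduction to the plane.} Let $\phi\in C_c^\infty(\R^2)$ satisfy $|\mathcal D\phi|\le1$. The characteristics $\gamma'=\phi(y,\gamma)$ do not cross, and satisfy $|\gamma''|\le1$. The difference $h$ of two of them has constant sign and $|h''|\le2$, so $|h'|^2\le4|h|$. Hence $|\phi(y,t)-\phi(y,t')|\le2|t-t'|^{1/2}$. Following the characteristic through $z$, we deduce that
\begin{equation}\label{eq:ilip}
|\phi(z')-\phi(z)|\le3|y'-y|+2|t'-t-\phi(z)(y'-y)|^{1/2}.
\end{equation}
This inequality passes to uniform limits.

Now let $\phi$ be any continuous function satisfying \eqref{eq:ilip}, and let $\Omega=\{x>\phi\}$. For $p\in\Sigma$ we have $p\cdot(x',y',t')\in\Omega$ whenever $x'>3|y'|+2|t'|^{1/2}$. This region contains a cone $\mathcal C$ around $e_1$. Every point of $\overline\Omega$ has the form $p\exp(he_1)$ with $p\in\Sigma$ and $h\ge0$, and $\exp(he_1)\mathcal C\subset\mathcal C$. So $\Omega$ is an intrinsic Lipschitz domain.

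By \eqref{eq:ilip}, the surface balls centered at $(\phi(z),z)$ correspond, up to constant changes of radius, to the windows
\[
R(z,r)=\{z':|y'-y|<r,\ |t'-t-\phi(z)(y'-y)|<r^2\}.
\]
These have area $4r^3$, so $\sigma$ is comparable to $dy\,dt$.

On $R(z,r)$, take the variance of $\phi$ in $t'$ for fixed $y'$, and average it over $y'$. Call the result $r^2V_\phi(z,r)^2$. Then $V_\phi\lesssim1$. For a unit vector $a=(a_1,a_2)$ and $B=B((\phi(z),z),Cr)$, we have both $q_B(a)\gtrsim|a_1|V_\phi$ and $q_B(a)\gtrsim|a_2|-C|a_1|$. Hence $\beta(B)\gtrsim V_\phi(z,r)$. It therefore suffices to find a uniform limit $\phi$ of functions as above such that
\begin{equation}\label{eq:V}
\int_0^1V_\phi(z,r)^2\,\frac{dr}r=\infty\qquad\text{for a.e.\ }z .
\end{equation}

\textbf{Step 2: one oscillation.} Let $\phi,\chi\in C_c^\infty(\R^2)$ with $0\le\chi\le1$, and let $0<b<1$. Let $w(z)$ be the value at $y=0$ of the characteristic of $\phi$ through $z$. Then $w$ is smooth, $\partial_yw+\phi\,\partial_tw=0$ and $\partial_tw>0$. Put
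\[
\rho=(\partial_tw)^{-1/2},\qquad\psi=\frac b\lambda\,\chi\rho\sin(\lambda^2w).
\]
As $\lambda\to\infty$, $\psi\to0$ uniformly, and
\begin{equation}\label{eq:xi}
\begin{aligned}
\xi:=\mathcal D(\phi+\psi)-\mathcal D\phi&=(\partial_y+\phi\partial_t)\psi+\psi\,\partial_t\phi+\psi\,\partial_t\psi\\
&=\tfrac12b^2\chi^2\sin(2\lambda^2w)+O(\lambda^{-1}).
\end{aligned}
\end{equation}
Also $\xi=\partial_y\psi+\partial_t(\phi\psi+\psi^2/2)$, so $\xi\to0$ in the sense of distributions.

Suppose that $\chi(z)=1$ and $\rho(z)/\lambda\le r\le2\rho(z)/\lambda$. On each $t'$-interval of the window, the phase $\lambda^2w$ is affine up to $o(1)$, and it increases by an amount in $[2-o(1),8+o(1)]$. The amplitude of $\psi$ there is at least $(1-o(1))br/2$, while $\phi$ varies by $O(r^2)$. So for large $\lambda$ there is an absolute $c>0$ such that
\begin{equation}\label{eq:Vb}
V_{\phi+\psi}(z,r)\ge cb\qquad\text{whenever }\chi(z)=1,\quad\rho(z)/\lambda\le r\le2\rho(z)/\lambda .
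\end{equation}
These pairs $(z,r)$ form a compact set. Hence \eqref{eq:Vb} persists, with $c/2$ in place of $c$, under sufficiently small uniform perturbations of $\phi+\psi$.

\textbf{Step 3: one stage.} Given $n\ge1$ and $\phi_0\in C_c^\infty(\R^2)$, let $\eps=2^{-n}$. Choose $b$ with $b^2\le\eps/2$, and let $I=\lceil b^{-2}\rceil$. Fix a cutoff $\chi_*$, equal to $1$ on $[-n,n]^2$ and supported in $[-n-1,n+1]^2$. Fix also a cutoff $\Theta$, equal to $1$ on $[-1/4,1/4]$ and supported in $[-1/2,1/2]$.

For $0\le i<I$, obtain $\phi_{i+1}$ from $\phi_i$ by Step 2, using
\[
\chi_i=\chi_*\,\Theta(M_i/\eps),\qquad M_i=\mathcal D\phi_i-\mathcal D\phi_0 .
\]
Take each frequency so large that the error in \eqref{eq:xi} is at most $\min\{b^2,\eps/(4I)\}$, and that $|\int M_i\xi|\le b^4$.

Since $\chi_i=0$ where $|M_i|\ge\eps/2$, induction gives
\[
|M_i|\le\frac\eps2+\frac{b^2}2+\frac{i\eps}{4I}\le\eps .
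\]
Moreover $\|M_{i+1}\|_2^2\le\|M_i\|_2^2+C_nb^4$, so $\|M_i\|_2^2\le2C_nb^2$. By Chebyshev's inequality, the set of $z\in[-n,n]^2$ with $\chi_i(z)\ne1$ has measure $\lesssim C_nb^2/\eps^2$. So does the set of those $z$ for which this happens for more than half of the indices $i$. We fix $b$ so small that the latter set has measure at most $2^{-n}$.

\textbf{Step 4: the limit.} Start from the zero function and perform the stages $n=1,2,\dots$ in succession. All the functions obtained satisfy $|\mathcal D\phi|\le\sum2^{-n}=1$. Choose the frequencies to grow so fast that:
\begin{itemize}
\item the functions converge uniformly, to a limit $\phi$;
\item the ranges of $r$ in \eqref{eq:Vb} are disjoint and contained in $(0,1)$;
\item every instance of \eqref{eq:Vb} holds for $\phi$, with constant $c/2$.
\end{itemize}
At each $z\in[-n,n]^2$ outside a set of measure $2^{-n}$, stage $n$ contributes at least $\frac I2(cb/2)^2\log2\gtrsim1$ to the integral in \eqref{eq:V}. The Borel--Cantelli lemma now gives \eqref{eq:V}.
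\end{proof}

\section{Proofs of the main results}\label{sec:proofs}

\begin{proof}[\textbf{Proof of Theorem~\ref{th:all}}]
The equivalence of (1) and (2) is Proposition~\ref{prop:CME}.

Assume (3). Proposition~\ref{prop:two}(1), with $F=\overline{\Delta_0}$, gives $\int_{\Delta_0}\log^+(k_0/f)\,d\sigma\le C\sigma_0$. Let $Z\subset\Delta_0$ satisfy $\omega(Z)\le\eta'\omega(\Delta_0)$. Splitting $Z$ according to whether $f>\sqrt{\eta'}\,k_0$, we get
\[
\sigma(Z)\le C\Big(\sqrt{\eta'}+\frac1{\log(1/\eta')}\Big)\sigma(\Delta_0).
\]
This is (2).

Assume (2). Given a small cube $R$, choose $\Delta_0\subset R$ of comparable size, and take $F$ from Lemma~\ref{lem:big}. By Proposition~\ref{prop:two}(2) and \eqref{eq:disc}, $\sum_{\T_F}\beta(B_Q)^2\sigma(Q)\le C\sigma(R)$. Hence $\sum_{Q\subset R}\beta(B_Q)^21_Q$ is bounded on half of $F$. Lemma~\ref{lem:JN} gives (3).
\end{proof}

\begin{proof}[\textbf{Proof of Theorem~\ref{th:point}}]
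By \eqref{eq:k} and Lebesgue differentiation, $\{f>0\}$ is covered, up to a null set, by countably many compact sets $F$ that satisfy \eqref{eq:T} for some $B_0$ and $T$. By Proposition~\ref{prop:two}(2), $J<\infty$ a.e.\ on each of them.

Conversely, let $S=\{J\le L\}$. Up to a null set, $S$ is covered by countably many compact sets $F\subset\Delta_0$, with $3r_0\le1$, such that $\sigma(S\cap\Delta(x,r))\ge\sigma(\Delta(x,r))/2$ for all $x\in F$ and $r\le r_0$. If $d_F(y)<r<r_0$, almost monotonicity gives
\[
\beta(y,r)^2\lesssim r^{1-N}\int_{S\cap\Delta(y,2r)}\beta(z,3r)^2\,d\sigma(z).
\]
By Fubini, $[\beta]_F\lesssim L\sigma_0<\infty$. Proposition~\ref{prop:two}(1) then shows that $f>0$ a.e.\ on $F$.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem~\ref{th:main}}]
Part (1) follows from Theorems~\ref{th:UR} and~\ref{th:all}.

For (2), let $\Omega\subset\Hh^1$ be the domain from Proposition~\ref{prop:example}. By Theorem~\ref{th:point}, $f=0$ a.e., so $\omega\perp\sigma$. By \eqref{eq:k}, $u(A_{B(x,r)})/r\to0$ as $r\to0$, for $\sigma$-a.e.\ $x\in\Delta_0$.

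Now let $\Pi:\G\to\Hh^1$ be a quotient map. Composing with an automorphism of $\Hh^1$, we may assume that $\Pi$ is an orthogonal projection between the horizontal layers. Then $\Pi$ maps each ball onto the ball of the same radius about the image of its center, and it pulls harmonic functions back to harmonic functions. Consequently $\Omega'=\Pi^{-1}(\Omega)$ is an intrinsic Lipschitz domain, its boundary is $\Sigma'=\Pi^{-1}(\Sigma)$, and $\delta_{\Omega'}=\delta_\Omega\circ\Pi$.

Preimages of $\sigma$-null sets are $\sigma'$-null. Indeed, the part of $\Sigma'\cap\Pi^{-1}B(x,r)$ in a fixed ball has an $r$-neighborhood of volume $\lesssim r^4$. By Ahlfors regularity, its $\sigma'$-measure is $\lesssim r^3$.

Near any point of $\Sigma'\cap\Pi^{-1}(\Delta_0)$, the function $u\circ\Pi$ is positive and harmonic in $\Omega'$, and vanishes on $\Sigma'$. By Lemma~\ref{lem:PDE}(2), it is comparable there to the Green function of $\Omega'$. Since $\Pi$ maps corkscrew points to corkscrew points, \eqref{eq:k} shows that the harmonic measure of $\Omega'$ has density zero $\sigma'$-a.e. It is therefore singular.
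\end{proof}

\begin{remark}[Dependencies of constants]
The constants $K$, $c_1$, $c_0$, $\theta_0$ and $c_*$ depend only on $\G$ and $M$. The constant $A$ is fixed after $c_0$. The ratio $\theta\le\theta_0$ is fixed next, and determines $\eps_0$, $C_0$ and $n_0$. In Theorem~\ref{th:UR}, $\eps$ is chosen after $c_*$ and the constant of Lemma~\ref{lem:tau}. Finally, $\Lambda$ is large enough that all balls used are admissible. The constants obtained by compactness are uniform but not explicit.
\end{remark}

\appendix

\section{Some auxiliary computations}

\begin{proof}[\textbf{Proof of Lemma~\ref{lem:half}}]
Normalize $\|\nabla v\|_2=1$. In case (N), subtract a constant so that $v$ is bounded in $W^{1,2}$ near $0$; in case (D) this follows from the Poincar\'e inequality. All norms below are taken on $H\cap B_c$, where $c$ decreases finitely many times.

Let $Y$ be a vector of bounded length in the Lie algebra of $W_a$, and put
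\[
D_hv(p)=v(\exp(hY)p)-v(p).
\]
Left translations by $W_a$ preserve $H$ and commute with $\nabla$. So $D_hv$ is harmonic and satisfies the same boundary condition as $v$.

Extend $v$ by Lemma~\ref{lem:ext}. The Poincar\'e inequality gives
\[
|\tilde v(p)-\tilde v(p')|\lesssim d(p,p')\big(\mathcal M|\nabla\tilde v|(p)+\mathcal M|\nabla\tilde v|(p')\big)
\]
for a.e.\ $p,p'$, where $\mathcal M$ is the maximal operator. Since $d(\exp(hY)p,p)\lesssim|h|^{1/s}$ near $0$, we get $\|D_hv\|_2\lesssim|h|^{1/s}$. Caccioppoli's inequality holds under either boundary condition, and upgrades this to $\|D_hv\|_{W^{1,2}}\lesssim|h|^{1/s}$.

Applying this estimate $s+1$ times gives $\|D_h^{s+1}v\|_{W^{1,2}}\lesssim|h|^{1+1/s}$. The exponent exceeds $1$. By Marchaud's inequality, $h\mapsto v(\exp(hY)\,\cdot)$ is therefore differentiable in $W^{1,2}$. Thus the right-invariant derivative of $v$ along $Y$ is bounded in $W^{1,2}$, and is a solution of the same type. By iteration, all such derivatives up to any fixed order are bounded in $W^{1,2}$.

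Use the coordinates $p=w\exp(ta)$, with $w\in W_a$, in which $X_a=\partial_t$. The right-invariant fields above span the tangent spaces of the level sets of $t$. The fields $X_b$ with $b\perp a$ are tangent to these level sets. The equation reads $\partial_t^2v=-\sum X_{b_i}^2v$, for an orthonormal basis $b_i$ of $a^\perp$, and so it controls the remaining derivatives. Sobolev embedding bounds the Euclidean $C^2$ norm of $v$, uniformly in $a$. Near $0$, Euclidean distance is $\lesssim d$, which completes the proof.
\end{proof}

\begin{lemma}[Intrinsic Lipschitz domains are chord-arc]\label{lem:lipCAD}
Every intrinsic Lipschitz domain is a chord-arc domain with unbounded boundary.
\end{lemma}

\begin{proof}
From $\overline\Omega\cdot\mathcal C\subset\Omega$ we get $(\G\setminus\Omega)\cdot\mathcal C^{-1}\subset\G\setminus\overline\Omega$. Both cones are open and dilation invariant. This gives both corkscrew conditions at all scales, and shows that $\Sigma$ is unbounded.

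For $p\in\Omega$ and $t>0$, we have $\delta(p\exp(ta))\ge\max\{\lambda t,\delta(p)-t\}\gtrsim\delta(p)+t$. By homogeneity and continuity, $d(p\exp(ta),q\exp(ta))\le\lambda t/4$ once $t\ge Cd(p,q)$. So these two rays provide Harnack chains of the required length.

Finally, $\exp(tb)\in\mathcal C$ for all $t>0$ and all $b$ close to $a$. For such $b$, the distribution $X_b1_\Omega$ is a nonnegative measure. Testing with a cutoff bounds its mass in a ball of radius $r$ by $Cr^{N-1}$. These vectors $b$ span $V_1$, so $\sigma(B)\lesssim r^{N-1}$.
\end{proof}

\end{document}
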